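\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\RP}{\mathbb{R}P^2}

\begin{document}
\title[Periods of non-wandering surface homeomorphisms]{The periods of non-wandering surface homeomorphisms and non-contractible closed geodesics on Riemannian or Finsler $\mathbb{R}P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the growth estimates of Liu, Wang and Yan from area preserving homeomorphisms of the annulus to non-wandering, orientation preserving homeomorphisms of all oriented surfaces of finite type, in any isotopy class. Up to a finite set, the set of prime-periods is a finite union of sets $d\mathbb{N}$, and each large prime-period $n$ is carried by at least a constant times $\varphi(n)$ orbits. This order is optimal. Moreover, the orbits in a given conjugacy class of a finite quotient of the fundamental group of the mapping torus are finite in number or grow at least quadratically. Using the Birkhoff sections of Cristofaro-Gardiner and Edtmair, we deduce that the number of non-contractible closed geodesics of length $\le l$ on every Riemannian $\RP$ grows at least like $l^2$, which proves a conjecture of Liu, Wang and Yan in a stronger form. On every Finsler $\RP$ there are exactly two such geodesics or the same bound holds.
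\end{abstract}

\maketitle

\section{Introduction}

By the Poincar\'e--Birkhoff theorem, an area preserving twist map of the annulus has a periodic orbit for each rational number in an interval. Neumann \cite{Neumann} counted these orbits. Franks \cite{Franks92} showed that a single periodic point can replace the twist condition, in that it already forces infinitely many. Liu, Wang and Yan made this quantitative. Let $N_{=n}$ be the number of interior periodic orbits of prime-period (that is, least period) $n$, and let $N_{\le n}=N_{=1}+\dots+N_{=n}$. These numbers may be infinite.

\begin{theorem*}[Liu--Wang--Yan \cite{LWY}]
Let $f$ be a homeomorphism of the open or closed annulus, isotopic to the identity and preserving a finite area, with a point of prime-period $k$. Then $\liminf N_{\le n}/n^2>0$, and this remains true if one omits the prime-periods divisible by a given prime not dividing $k$. If $f^k\ne\mathrm{Id}$, then $\liminf N_{=kn}\log\log n/n>0$.
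\end{theorem*}

Quadratic growth has since been found elsewhere. Albach \cite{Albach} proved that the growth exponent is at least two for closed geodesics on reversible Finsler two-spheres. Cristofaro-Gardiner and Edtmair \cite{CGE} showed that every three-dimensional Reeb flow has a Birkhoff section. Peng \cite{Peng} stated a quadratic bound for the total number of closed orbits of such a flow when there are more than two; see the account in \cite[Section 1.7]{HLW}. For non-degenerate star-shaped hypersurfaces in $\R^4$, Hu, Li and Wu \cite{HLW} obtained sharp quadratic bounds for each sign of the index, and finer counts under convexity and symmetry assumptions.

The surface maps in these works have genus zero or are exact, so no area flows across an invariant isotopy class of curves. For general conservative maps, Le Calvez \cite{LC22} characterized the non-wandering homeomorphisms with finitely many periodic points in genus at least two. Area preserving maps with rational rotation direction are studied in \cite{GLP,Prasad}. Here we give a growth theorem with no condition on the genus, the isotopy class or the flux, and without an invariant area.

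\subsection{The periods of non-wandering surface homeomorphisms}

Let $S$ be a connected oriented surface of finite type, that is, a closed surface $\bar S$ with finitely many points removed. A compact surface with boundary is replaced by its interior. A homeomorphism $f$ is \emph{non-wandering} if every non-empty open set meets one of its forward images. This holds if $f$ preserves a finite measure of full support. Let $\varphi$ be Euler's function.

\begin{theorem}\label{thm:periods}
Let $f$ be an orientation preserving non-wandering homeomorphism of $S$. There are a finite, possibly empty, set $D$ of positive integers and a constant $\kappa>0$ such that, for all large $n$,
\[
N_{=n}\ge\kappa\,\varphi(n)\quad\text{if some $d\in D$ divides $n$},\qquad N_{=n}=0\quad\text{otherwise.}
\]
\end{theorem}

A periodic orbit $O$ traces a closed curve in the mapping torus $M_f$, and so determines a conjugacy class $[O]$ in $\pi_1(M_f)$. Let $\theta$ be a homomorphism from $\pi_1(M_f)$ to a finite group $G$, and let $C$ be a conjugacy class of $G$. We write $N_{\le n,C}$ for the number of orbits of prime-period at most $n$ with $\theta([O])\subset C$. We call $C$ \emph{abundant} if $\liminf N_{\le n,C}/n^2>0$.

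\begin{theorem}\label{thm:classes}
Let $f$ be as in Theorem \ref{thm:periods}. If infinitely many periodic orbits satisfy $\theta([O])\subset C$, then $C$ is abundant.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[i)] A non-wandering homeomorphism of any connected compact surface, orientable or not, has finitely many interior periodic orbits or satisfies $\liminf N_{\le n}/n^2>0$.
\item[ii)] For $f$ as in Theorem \ref{thm:periods}, the orbits whose prime-period lies in a given arithmetic progression are finite in number or grow at least quadratically.
\item[iii)] Let $f$ be a non-wandering homeomorphism of the open annulus, isotopic to the identity, with at least two different prime-periods. Then Theorem \ref{thm:periods} holds with $D=\{d\}$, where $d$ is the greatest common divisor of all prime-periods.
\end{itemize}
\end{corollary}

\begin{remark}
The orders $\varphi(n)$ and $n^2$ are optimal: Neumann's example \cite{Neumann}, recalled in \cite[Remark 1]{LWY}, has $N_{=n}=O(\varphi(n))$. Some recurrence is necessary, since there are diffeomorphisms of the sphere whose prime-periods are the powers of two \cite{BF}. In contrast with the annulus, $D$ may need several elements. Take the rotation of order six of the hexagonal torus, and compose it with equivariant area preserving twists supported near its orbits of periods two and three. Then $D=\{2,3\}$.
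\end{remark}

\subsection{Non-contractible closed geodesics on Riemannian or Finsler $\RP$}

In \cite{LWY} a quadratic bound for non-contractible closed geodesics on $\RP$ is obtained under positive curvature in the Riemannian case. In the Finsler case a corresponding dichotomy is obtained under a pinching condition. It is conjectured there that every Riemannian metric has infinitely many such geodesics, growing at least like the prime numbers. We remove both curvature assumptions. All metrics are smooth, and we count prime oriented closed geodesics up to a shift of the parameter.

\begin{theorem}\label{thm:riem}
For every Riemannian or reversible Finsler metric on $\RP$ there is $\kappa>0$ such that, for all large $l$, there are at least $\kappa l^2$ non-contractible closed geodesics of length $\le l$.
\end{theorem}

\begin{theorem}\label{thm:finsler}
Every Finsler metric on $\RP$ has exactly two non-contractible closed geodesics, or satisfies the conclusion of Theorem \ref{thm:riem}.
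\end{theorem}

Katok's metrics \cite{Katok} show that the first alternative occurs. Both theorems come from a statement on Reeb flows.

\begin{theorem}\label{thm:reeb}
Consider the Reeb flow of a smooth contact form on a closed connected three-manifold $Y$.
\begin{itemize}
\item[i)] Let $C$ be a conjugacy class in a finite quotient of $\pi_1(Y)$. Either finitely many simple closed orbits have class $C$, or for some $\kappa>0$ and all large $l$ at least $\kappa l^2$ of them have period $\le l$.
\item[ii)] Suppose that $H_1(Y;\Z)$ is cyclic of finite order $m\ge2$. If only finitely many simple closed orbits represent a generator, then at most two do. If moreover $m$ is a prime power, then none or two do.
\end{itemize}
\end{theorem}

Theorems \ref{thm:riem}--\ref{thm:reeb} use the recent preprint \cite{CGE}. Theorems \ref{thm:periods} and \ref{thm:classes} and Corollary \ref{cor} do not.

\subsection{Organization of the paper}
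Section 2 collects the tools from arithmetic and surface topology. Section 3 proves Theorems \ref{thm:periods} and \ref{thm:classes} and Corollary \ref{cor}. Section 4 treats Reeb flows and closed geodesics.

\section{Preliminaries}

\subsection{Counting primitive vectors}

\begin{lemma}\label{lem:count}
\begin{itemize}
\item[i)] The number of irreducible fractions with denominator $q$ in a bounded open interval $J$ is asymptotic to $|J|\varphi(q)$.
\item[ii)] Let $h_0\in\Z^2$ be primitive and $m\ge1$. Every non-empty open cone in $\R^2$ contains, for some $\kappa>0$ and all large $n$, at least $\kappa n^2$ primitive vectors $h\equiv h_0\pmod m$ with $|h|\le n$.
\end{itemize}
\end{lemma}

\begin{proof}
Part i) is due to Neumann \cite{Neumann}; see \cite[Section 2.1]{LWY}. For ii), we may assume that the cone is a convex sector, meeting the unit disk in area $a$. An integer $j$ dividing some $h\equiv h_0$ is prime to $m$. For such $j$, the vectors $h\equiv h_0$ divisible by $j$ form a coset of $mj\Z^2$. By M\"obius inversion the number in question is
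\[
\sum_{j\le n,\ (j,m)=1}\mu(j)\Big(\frac{an^2}{m^2j^2}+O\big(\tfrac nj\big)\Big)=\frac{an^2}{m^2}\prod_{p\nmid m}(1-p^{-2})+O(n\log n).\qedhere
\]
\end{proof}

\subsection{Two fixed point theorems}

\begin{theorem}[Brouwer, see \cite{Franks88}]\label{thm:brouwer}
If an orientation preserving homeomorphism $F$ of the plane has no fixed point, then every point has a neighborhood $U$ with $F^j(U)\cap U=\emptyset$ for all $j\ne0$. Hence the number of visits of an orbit to a compact set is bounded in terms of that set.
\end{theorem}

\begin{theorem}[Ker\'ekj\'art\'o, see \cite{Guillou}]\label{thm:PB}
Let $g$ be a lift to the strip of a homeomorphism $\hat g$ of the closed annulus isotopic to the identity. Suppose that $g$ moves the two boundary lines in opposite directions and has no fixed point. Then some essential circle in the interior of the annulus is disjoint from its image by $\hat g$.
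\end{theorem}

\subsection{Markings and lifts}

From now on $f$ is as in Theorem \ref{thm:periods}, and we extend it to $\bar S$. The positively recurrent points of $f$ are dense, and all iterates of $f$ are non-wandering.

A \emph{marking} is a finite invariant set $P\subset\bar S$ containing $\bar S\setminus S$ such that $S_P=\bar S\setminus P$ has negative Euler characteristic. We give $S_P$ a complete hyperbolic metric of finite area, with universal cover $\D$ and deck group $\pi$. Let $\Gamma=\Gamma_P$ be the group of lifts $\gamma$ of the iterates $f^n$, each labelled by its exponent $n=\deg\gamma$. Its elements extend to homeomorphisms of the closed disk, and their action on the circle at infinity is unchanged by an isotopy of $f$ relative to $P$; see \cite{CC}.

The group $\Gamma$ is the fundamental group of the mapping torus of $f|_{S_P}$. If $O\subset S_P$ is an orbit of prime-period $n$, the stabilizer of a lift of a point of $O$ is generated by an element of degree $n$. We take the conjugacy class of this element as $[O]$. (The opposite convention only replaces $C$ by $C^{-1}$.) For $P\subset P'$ there is a natural surjection $\Gamma_{P'}\to\Gamma_P$ that respects degrees and classes of orbits. In the same way $\theta$ is defined on every $\Gamma_P$.

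Let $c$ be an oriented simple closed geodesic in $S_P$ whose isotopy class is periodic under $f$, and let $d_c$ be the period of its oriented class. Fix a lift $\tilde c$, and let $T$ generate its stabilizer in $\pi$. The subgroup $H_c\subset\Gamma$ fixing both ends of $\tilde c$ is isomorphic to $\Z^2$, and $\deg H_c=d_c\Z$. It acts on the open arcs $I_L$ and $I_R$ at infinity to the left and right of $\tilde c$. The translation numbers on these arcs are homomorphisms
\[
\rho_L,\rho_R:H_c\to\R,\qquad\rho_L(T)=\rho_R(T)=1 .
\]
We call $c$ \emph{twisted} if $\rho_L\ne\rho_R$. In that case $(\rho_L,\rho_R)$ maps $H_c$ isomorphically onto a lattice in $\R^2$. The quotient $(\D\cup I_L\cup I_R)/T$ is a closed annulus.

The lifts of $c$ are the oriented edges of a tree $\mathcal T_c$, whose vertices are the complementary regions. An edge points to the side on its right. The elements of $\Gamma$ of degree divisible by $d_c$ act on $\mathcal T_c$ and preserve the orientations.

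\subsection{The Nielsen--Thurston form}

We refer to \cite{BLM,FM}. Relative to a marking $P$, the map $f$ is isotopic to a homeomorphism $\Phi$ that permutes disjoint annuli $A_c$ around the curves $c$ of the canonical reduction system $\mathcal C(P)$. The complementary \emph{pieces} have negative Euler characteristic, and the first return map of each piece is periodic or pseudo-Anosov. We use the following facts.

\begin{itemize}
\item[(N1)] A curve of $\mathcal C(P)$ has geometric intersection number zero with every simple closed curve whose isotopy class is periodic.
\item[(N2)] If the pieces on both sides of $c\in\mathcal C(P)$ are periodic, a power of $\Phi$ that is the identity on them is a non-zero power of the Dehn twist on $A_c$.
\item[(N3)] For each periodic orbit of $\Phi$ through a non-singular interior point of a pseudo-Anosov piece, $f$ has an orbit with the same prime-period and the same class in $\Gamma$. Different such orbits of $\Phi$ have different classes \cite{Boyland,JG}.
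\end{itemize}

Fact (N3) is usually stated for compact surfaces. It applies here because $f$ is a uniform limit of diffeomorphisms isotopic to it relative to $P$, and orbits in a fixed non-peripheral class stay away from $P$.

Through the isotopy, each $\gamma\in\Gamma$ corresponds to a lift $\gamma_\Phi$ of $\Phi^{\deg\gamma}$. For a piece $X$ let $d_X$ be its period, and let $K_X\subset\Gamma$ be the stabilizer of a lift $\tilde X$. Then $\deg K_X=d_X\Z$. The group $H_c$ is the stabilizer of a lift of either boundary circle of $A_c$, so it lies in the group of each adjacent piece.

Let $X$ be periodic, with first return map of order $r$. The \emph{fiber} of $X$ is the central element $\zeta\in K_X$ of degree $d_Xr$ for which $\zeta_\Phi$ is the identity on $\tilde X$. It lies in the stabilizer of each boundary line and each cusp of $\tilde X$. It is primitive there, because a non-trivial orientation preserving periodic map has no fixed point on a boundary circle or close to a puncture.

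In the situation of (N2), $c$ is twisted. Indeed, the fiber on the left has fixed points in $I_L$, the fiber on the right has fixed points in $I_R$, and their powers of equal positive degree differ by a non-zero power of $T$.

\subsection{Forgetting marked points}\label{sec:blocks}

Let $P\subset P'$ be markings, and let $\Phi$ be the Nielsen--Thurston form relative to $P'$. Call a curve of $\mathcal C(P')$ \emph{trivial} if it bounds a disk in $\bar S$ containing at most one point of $P$. Since $\chi(S_P)<0$, such disks are nested or disjoint. Removing from $S_P$ the annuli around the non-trivial curves leaves subsurfaces that we call \emph{blocks}.

A block $Z$ is $\pi_1$-injective in $S_P$, and it is an annulus or has $\chi(Z)<0$. It is obtained from a single piece $X$, its \emph{main piece}, by filling the punctures in $P'\setminus P$ and attaching disks with at most one puncture. So $\pi_1(X)\to\pi_1(Z)$ is onto, and $K_X\subset\Gamma_{P'}$ maps onto the stabilizer $K_Z\subset\Gamma_P$ of a lift of $Z$.

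Put $k=|\chi(S_P)|$. At most $k$ blocks have negative Euler characteristic, and the non-trivial curves fall into at most $3k/2$ isotopy classes of $S_P$. A power of $\Phi$ that preserves such a class with its orientation preserves each of the parallel curves in it. Hence every block has period at most $3k$.

\section{Proof of the main theorem}

The plan is as follows. Each pseudo-Anosov piece and each canonical curve, for any marking, produces many periodic orbits. Conversely, once a long orbit is added to the marking, it is accounted for by such a piece or curve of bounded period. Marking finitely many orbits and passing to annular covers is the strategy used for Reeb return maps in \cite{Peng,HLW}.

The difficulty is that the Poincar\'e--Birkhoff theorem may fail in the annular cover of a twisted curve, because the dynamics can flow across the curve. Proposition \ref{prop:key} shows that a periodic orbit then crosses the curve. An alternative of this kind is due to Le Calvez \cite{LC22} for Dehn twist maps of closed surfaces, and Step 2 below adapts the forcing argument of Le Calvez and Tal \cite{LCT}. Our version makes no assumption on the isotopy class away from the curve, which is what allows us to control the exact periods.

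\begin{proposition}\label{prop:key}
Let $c$ be a twisted curve in $S_P$. At least one of the following holds.
\begin{itemize}
\item[a)] Every $h\in H_c$ with $\rho_L(h)\rho_R(h)<0$ has a fixed point in $\D$.
\item[b)] Some $F\in\Gamma$, of degree divisible by $d_c$, has a fixed point in $\D$ and acts on $\mathcal T_c$ as a non-trivial translation along an axis.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that a) fails for $g\in H_c$. Then $\deg g\ne0$, and we may assume $\deg g>0$. Replace $f$ by $f^{\deg g}$, and $\Gamma$ and $H_c$ by the corresponding subgroups. Now $\deg g=1$, $H_c=\langle T,g\rangle$, and all of $\Gamma$ acts on $\mathcal T_c$. Write $e_0=\tilde c$.

Theorem \ref{thm:PB} gives a $T$-invariant line $\lambda\subset\D$, within some distance $r$ of $e_0$, that is disjoint from $g\lambda$. Let $L$ and $R$ be the closed regions of $\D$ on its left and right. After reversing $c$ if necessary, $gR\subset\operatorname{int}R$. The strip $Q=R\cap gL$ is compact modulo $T$.

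For an edge $e=\sigma e_0$ with $\sigma\in\pi$, put $L_e=\sigma L$ and $R_e=\sigma R$. Every $\gamma\in\Gamma$ has the form $\sigma g^{\deg\gamma}$ with $\sigma\in\pi$, so
\begin{equation}\label{eq:mono}
\gamma R_e\subset R_{\gamma e}\ \text{ if }\deg\gamma\ge0,\qquad\gamma L_e\subset L_{\gamma e}\ \text{ if }\deg\gamma\le0 .
\end{equation}
Write $e\prec e'$ if the left half-plane of $e$ is properly contained in that of $e'$. Choose $b\ge1$ so that two half-planes separated by $b$ edges are more than $2r$ apart. Write $e\ll e'$ if $e\prec e'$ and at least $b$ edges lie between them. These relations are $\Gamma$-invariant. We have two disjointness criteria.
\begin{itemize}
\item[(D1)] If the left half-planes of $\gamma e_0$ and $\gamma'e_0$ are separated by $b$ edges, then $\gamma L\cap\gamma'L=\emptyset$. The same holds for right half-planes and $R$.
\item[(D2)] If $\gamma e_0\ll\gamma'e_0$ and $\deg\gamma\le\deg\gamma'$, then $\gamma L\cap\gamma'R=\emptyset$.
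\end{itemize}
To prove them, apply to both sets a power of $g$ that makes the degrees in front of $L$ non-positive and those in front of $R$ non-negative. By \eqref{eq:mono}, the two images lie in the $r$-neighborhoods of half-planes more than $2r$ apart.

\medskip
\emph{Step 1. There are $\delta_1,\delta_2,\delta_3\in\Gamma$ of positive degree with $\delta_ie_0\ll e_0$ and $\delta_3\delta_2\delta_1L\cap R\ne\emptyset$.}

The lines $\sigma\lambda$, $\sigma\in\pi$, form a locally finite family, as do the edges. Choose a small open disk $U\subset\operatorname{int}Q$ that misses all of them, and let $v$ be the vertex containing $U$. Put $A=\{e:U\subset R_e\}$. Apart from finitely many exceptions, an edge belongs to $A$ exactly when it points toward $v$.

Suppose that $\deg\gamma>0$ and $\gamma U\cap U\ne\emptyset$. We claim that $\gamma e_0\prec e_0$. By \eqref{eq:mono} we have $\gamma A\subset A$. Clearly $e_0\in A$. On the other hand $\gamma^{-1}e_0\notin A$, since otherwise $\gamma U\subset g^{\deg\gamma}R\subset gR$, which misses $U$. So $\gamma^je_0\in A$ exactly when $j\ge0$. In particular these edges are distinct. They point toward $v$ for large positive $j$, and away from $v$ for large negative $j$.

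If $\gamma$ fixed a vertex, the edges $\gamma^je_0$ would all point toward it or all point away from it. The same would then hold for $v$, with finitely many exceptions, which is false. So $\gamma$ has an axis. The same reasoning, with the axis in place of the fixed vertex, shows that $e_0$ lies on the axis. Since $\gamma^je_0$ points toward $v$ for large $j$, the translation goes against the orientation of $e_0$. This proves the claim.

Now take $z\in U$ whose projection is positively recurrent. There are $\gamma_1,\gamma_2,\dots$ of positive degree with $\gamma_j\cdots\gamma_1z\in U$ for all $j$. By the claim, a product $\delta$ of $b+1$ of them satisfies $\delta e_0\ll e_0$. Group the first $3(b+1)$ into three consecutive products $\delta_1,\delta_2,\delta_3$. Since $U\subset gL\cap R$, it remains to replace $\delta_1$ by $\delta_1g$.

\medskip
\emph{Step 2. Put $\eta=\delta_2^{-1}\delta_3^{-1}$. For large $N$, the element $F=g^N\delta_2$ satisfies}
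\begin{equation}\label{eq:force}
F^i\delta_1L\cap\eta R\ne\emptyset\qquad\text{for all }i\ge0 .
\end{equation}

Let $J_L\subset I_L$ be a compact interval containing the ends of $\delta_1e_0$, of $\delta_2e_0$, and of all edges between these and $e_0$. Define $J_R\subset I_R$ in the same way from $\delta_2^{-1}e_0$ and $\delta_3^{-1}e_0$. Choose $N\ge\deg\delta_1+\deg\delta_3$ so large that $g^N$ moves each of $J_L$ and $J_R$ off itself. The two intervals move in opposite directions, because $\rho_L(g)\rho_R(g)<0$. Note that $Fe_0\ll e_0$, so $F$ is a non-trivial translation of $\mathcal T_c$.

The case $i=0$ of \eqref{eq:force} is Step 1. It shows that $\delta_1L\cup\eta R$ contains a path with ideal endpoints in $J_L$ and $J_R$. Assume \eqref{eq:force} for some $i$ and apply $F$. Then
\[
F^{i+1}\delta_1L\ \cup\ g^N\delta_3^{-1}R
\]
contains a path with ideal endpoints in $g^NJ_L$ and $g^NJ_R$. The endpoints of the two paths are linked, so the paths meet. By (D1), $F^{i+1}\delta_1L$ misses $\delta_1L$, and $g^N\delta_3^{-1}R$ misses $\eta R$. By (D2) and the choice of $N$, $\delta_1L$ misses $g^N\delta_3^{-1}R$. The only possibility left is that $F^{i+1}\delta_1L$ meets $\eta R$.

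\medskip
\emph{Step 3. The element $F$ has a fixed point in $\D$.}

For large $i$, take $z_0\in\delta_1L$ with $F^iz_0\in\eta R$, and put $z_j=F^jz_0$ for $0\le j\le i$. Then $z_j\in F^j\delta_1L\cap F^{j-i}\eta R$, and $F^j\delta_1e_0\ll e_0\ll F^{j-i}\eta e_0$. By (D2), $z_j\notin g^tR$ for $t\ge\deg(F^j\delta_1)$, and $z_j\notin g^tL$ for $t\le\deg(F^{j-i}\eta)$. So there is a largest integer $t_j$ with $z_j\in g^{t_j}R$. We have
\[
z_j\in g^{t_j}Q,\qquad t_0<\deg\delta_1,\qquad t_i\ge\deg\eta .
\]
Since $z_{j+1}\in Fg^{t_j+1}L\cap g^{t_{j+1}}R$, criterion (D2) gives
\[
\tau_j:=\deg F+t_j-t_{j+1}\ge0 .
\]
For large $i$ the sum $\tau_0+\dots+\tau_{i-1}$ is at most $2i\deg F$. Put $K=8\deg F$. At most $i/4$ of the $\tau_j$ exceed $K$, so at least $i/2-1$ indices $0<j<i$ satisfy $\tau_{j-1},\tau_j\le K$.

We show that, for these indices, $z_j$ lies in a compact set independent of $i$. Let $Q_0$ be a compact fundamental domain of $T$ in $Q$. Choose $u\in H_c$ of degree $-t_j$ with $w=uz_j\in Q_0$. Then $w\in uFg^{t_{j-1}+1}L$, and the element in front of $L$ has degree $\tau_{j-1}+1\le K+1$. By \eqref{eq:mono},
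\[
g^{-K-1}w\in L_e,\qquad\text{where }e=g^{-K-1}uFe_0\prec e_0 .
\]
If $e\prec e_0$ and $L_e$ meets the compact set $g^{-K-1}Q_0$, then $e$ passes within a bounded distance of a fixed point of $e_0$. So $e$ belongs to a fixed finite set of edges. Thus $u$ sends a given end of $Fe_0$ into a fixed finite subset of $I_L$, and $\rho_L(u)$ is bounded.

Likewise $w\in uF^{-1}g^{t_{j+1}}R$, where the degree is $-\tau_j\ge-K$. Hence $g^Kw\in R_e$ with $e=g^KuF^{-1}e_0\succ e_0$, and $\rho_R(u)$ is bounded. Since $c$ is twisted, $u$ belongs to a fixed finite set. So $z_j\in u^{-1}Q_0$ lies in a fixed compact set.

Orbits of $F$ therefore visit a compact set arbitrarily many times. By Theorem \ref{thm:brouwer}, $F$ has a fixed point, and b) holds.
\end{proof}

The next lemma is a weak form of the Chebotarev theorem for hyperbolic systems; compare \cite{PP}.

\begin{lemma}\label{lem:pA}
Let $X$ be a pseudo-Anosov piece for some marking. Then $N_{=n}\ge n$ for all large multiples $n$ of $d_X$. For every $\gamma\in K_X$, the class of $\theta(\gamma)$ is abundant.
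\end{lemma}

\begin{proof}
Multiplying $\gamma$ by an element of $K_X\cap\ker\theta$, we may assume that $\deg\gamma=jd_X$ with $j>0$. Let $\Lambda>1$ be the dilatation of the first return map of $X$. Let $X'$ be the finite cover of $X$ with group $\pi_1(X)\cap\ker\theta$. Then $\gamma_\Phi$ induces a pseudo-Anosov map $\gamma'$ of $X'$ with dilatation $\Lambda^j$.

A Markov partition shows that, for large $N$, the map $\gamma'^N$ has at least a constant times $\Lambda^{jN}$ non-singular interior fixed points. Only $O(\Lambda^{jN/2})$ of them project to points of period less than $jN$ for the first return map. The others give at least a constant times $\Lambda^{jN}/N$ orbits of $\Phi$ with prime-period $jd_XN$. Their classes have the form $\sigma\gamma^N$ with $\theta(\sigma)=1$. By (N3), $f$ has as many orbits with these periods and classes.

Taking $N\equiv1\pmod{|G|}$ proves the second assertion. Taking $G$ trivial and $j=1$ proves the first.
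\end{proof}

\begin{lemma}\label{lem:curve}
Let $c\in\mathcal C(P)$ for some marking $P$. There is $\kappa>0$ with $N_{=n}\ge\kappa\varphi(n)$ for all large multiples $n$ of $d_c$. For every primitive $h_0\in H_c$, the class of $\theta(h_0)$ is abundant.
\end{lemma}

\begin{proof}
If a piece $X$ adjacent to $c$ is pseudo-Anosov, then $H_c\subset K_X$, so $d_X$ divides $d_c$ and Lemma \ref{lem:pA} applies. Otherwise $c$ is twisted, and we use Proposition \ref{prop:key}.

Suppose that a) holds. Let $g\in H_c$ have degree $d_c$, and let $\rho_-<\rho_+$ be the numbers $\rho_L(g)$ and $\rho_R(g)$. Consider the cone of elements
\[
h=g^qT^{-p},\qquad q>0,\qquad\rho_-<\frac pq<\frac{\rho_-+\rho_+}{2}.
\]
They satisfy $\rho_L(h)\rho_R(h)<0$ and $\rho_L(h)+\rho_R(h)>0$. Each has a fixed point in $\D$, and its only fixed points at infinity are the ends of $\tilde c$.

Let $\gamma\in\Gamma$ conjugate one element of the cone to another, or to itself. Then $\gamma$ preserves the pair of ends of $\tilde c$. It cannot exchange them, as that would change the sign of $\rho_L+\rho_R$. So $\gamma\in H_c$. It follows that distinct elements of the cone are not conjugate, and that a primitive one is not a proper power in $\Gamma$. Thus the primitive elements $h$ of the cone are the classes of distinct orbits, of prime-period $\deg h=d_cq$.

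The first assertion follows from Lemma \ref{lem:count} i) and the inequality $\varphi(d_cq)\le d_c\varphi(q)$. The second follows from Lemma \ref{lem:count} ii), since $\theta(h)=\theta(h_0)$ when $h\equiv h_0$ modulo $|G|$.

Suppose now that b) holds. Let $\tilde z$ be a fixed point of $F$, let $O$ be the orbit of its projection, and put $P'=P\cup O$. We use the blocks of Section \ref{sec:blocks}, with $\Phi$ the form relative to $P'$. The isotopy from $f$ to $\Phi$ is relative to $O$, so $F_\Phi$ fixes $\tilde z$.

The curve $c$ is not isotopic in $S_P$ to a curve $c'\in\mathcal C(P')$. Otherwise a power of $F_\Phi$ would permute the lifts of $A_{c'}$ and preserve the complementary region containing $\tilde z$, so a power of $F$ would fix a vertex of $\mathcal T_c$. By (N1), $c$ can be made disjoint from all non-trivial curves of $\mathcal C(P')$. Hence $c$ is a non-peripheral curve in a block $Z$ with $\chi(Z)<0$. The lift of $Z$ carrying $\tilde c$ is unique, so $H_c\subset K_Z$.

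If the main piece of $Z$ were periodic, a power of $\Phi$ would be isotopic to the identity on $Z$, by the Alexander trick in the attached disks. A simple closed curve in $Z$ that crosses $c$ essentially would then contradict (N1). So the main piece is pseudo-Anosov, and its group maps onto $K_Z\supset H_c$. We conclude by Lemma \ref{lem:pA}.
\end{proof}

\begin{lemma}\label{lem:long}
Let $P$ be a marking and $B=126\chi(S_P)^2$. Let $O\subset S_P$ be an orbit of prime-period $n>B$. For the marking $P'=P\cup O$, the following hold.
\begin{itemize}
\item[i)] Some divisor $d\le B$ of $n$ equals $d_X$ for a pseudo-Anosov piece $X$, or equals $d_c$ for a curve $c\in\mathcal C(P')$.
\item[ii)] The class $[O]$ in $\Gamma_P$ is the image of an element of $K_X$ for a pseudo-Anosov piece $X$, or of a primitive element of $H_c$ for a curve $c\in\mathcal C(P')$.
\end{itemize}
\end{lemma}

\begin{proof}
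Put $k=|\chi(S_P)|$. Let $z\in O$, let $Z$ be the block containing $z$, and let $X$ be its main piece. Then $d_X\le3k$, $d_X$ divides $n$, and $[O]$ is represented in $K_Z$. If $X$ is pseudo-Anosov, both assertions follow.

Assume that the first return map of $X$ is periodic of order $r$. Coning it over the attached disks gives a periodic map of $Z$. There are two cases.

\emph{Case 1: $Z$ is an annulus, and this map preserves its boundary circles.} The map is conjugate to a rotation. A boundary curve $c$ of $Z$ has $d_c$ dividing $d_X$, which gives i).

\emph{Case 2: $\chi(Z)<0$, or the map exchanges the boundary circles of an annulus.} Then $r\le42k$ by the Hurwitz bound, or $r=2$. So $d_Xr\le B<n$, and $z$ is not a puncture of $X$. It lies in an attached disk, bounded by a side of some annulus $A_c$. Both $\Phi^{d_Xr}$ and $\Phi^n$ preserve this disk. Hence $d_c\le B$ and $d_c$ divides $n$, which gives i).

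For ii), let $X_z$ be the piece having $z$ as a puncture. If it is pseudo-Anosov we are done, so suppose that it is periodic. It has non-empty boundary, since otherwise we would be in Case 2 with $X_z=X$. If $\Phi^n$ is the identity on $X_z$, then $[O]$ is the image of the fiber of $X_z$, which is primitive in $H_c$ for an adjacent curve $c$.

Suppose that $\Phi^n$ is not the identity on $X_z$. Then $X_z\ne X$, because a rotation of the annulus acts freely in Case 1, and $z$ is not a puncture of $X$ in Case 2. So $X_z$ lies in an attached disk. Its outer boundary, a side of some $A_c$, bounds a disk $\Delta\supset X_z$ with at most one point of $P$. The first return map of $X_z$ extends to a rotation of $\Delta$, and $z$ must be its center. Hence $n=d_c$. The group $H_c$ maps onto the fundamental group of the mapping torus of $\Delta\setminus P$, which contains $[O]$. So $[O]$ is the image of an element of degree $d_c$, and such an element is primitive.
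\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
If $f$ has finitely many periodic orbits, take $D=\emptyset$. Otherwise fix a marking $P$, and let $B$ be as in Lemma \ref{lem:long}. Let $D$ be the set of integers $d\le B$ that occur, for some marking, as $d_X$ with $X$ pseudo-Anosov or as $d_c$ with $c$ canonical. Lemmas \ref{lem:pA} and \ref{lem:curve} give the lower bound for the large multiples of each of these finitely many integers. By Lemma \ref{lem:long} i), every large prime-period is such a multiple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
If the orbits of class $C$ have bounded prime-periods, then $N_{\le n,C}=\infty$ for large $n$. Otherwise fix a marking $P$, and apply Lemma \ref{lem:long} ii) to an orbit of class $C$ in $S_P$ with prime-period greater than $B$. By Lemma \ref{lem:pA} or Lemma \ref{lem:curve}, $C$ is abundant.
\end{proof}

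\begin{remark}
The proof shows that $D$ is empty exactly when $f$ is isotopic to a periodic map relative to every marking. If $\chi(S)<0$, we may take $P=\bar S\setminus S$, and all elements of $D$ are then at most $126\chi(S)^2$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
For i), pass to the orientation preserving lift to the orientation cover, or to $f^2$, if necessary. Recurrent points remain dense, and periods and numbers of orbits change by a factor of at most two. Then apply Theorem \ref{thm:classes} with $G$ trivial. For ii), let $\theta$ be the degree modulo the difference of the progression.

For iii), mark the two ends $p_\pm$ and finitely many orbits whose prime-periods are not all equal and have greatest common divisor $d$. The piece $X$ with puncture $p_+$ is invariant. If $X$ is pseudo-Anosov or has an invariant boundary circle, Lemma \ref{lem:pA} or Lemma \ref{lem:curve} gives the bound for all large $n$.

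Otherwise $\Phi|_X$ extends to a rotation of the sphere of some order $r$. The fixed point $p_-$ is then a puncture of $X$, and all other punctures and all boundary circles of $X$ have period $r$. So $r$ divides the prime-period of every marked orbit, and hence divides $d$. These periods are not all equal to $r$, so $X$ has a boundary curve $c$. Now apply Lemma \ref{lem:curve} with $d_c=r$.
\end{proof}

\section{Non-contractible closed geodesics on Riemannian or Finsler $\RP$}

Every Riemannian two-sphere has infinitely many closed geodesics \cite{Bangert,Franks92}, and so does every reversible Finsler two-sphere \cite{DMMS}. These theorems and the growth estimates in \cite{Hingston,Albach} do not say whether the geodesics are invariant under a given free involution. That is the question for $\RP$, and Theorem \ref{thm:classes} is designed to detect it.

We use two results on Reeb flows. Let $\alpha$ be a smooth contact form on a closed connected three-manifold $Y$, with Reeb vector field $V$.

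\begin{theorem}[\cite{CGE}]\label{thm:CGE}
The Reeb flow has a Birkhoff section. This is an immersed compact surface $\Sigma$ whose boundary is mapped onto a finite union $\mathcal L_0$ of closed orbits, whose interior is embedded in $Y\setminus\mathcal L_0$ and transverse to $V$, and which meets every orbit segment of some fixed length $t_0$.
\end{theorem}

\begin{theorem}[\cite{CGHHL1,CGHHL2}]\label{thm:two}
If the first Chern class of $\ker\alpha$ is torsion, there are two or infinitely many simple closed orbits. If there are two, they are the cores of a genus one Heegaard splitting.
\end{theorem}

For a finite union $\mathcal L$ of closed orbits, let $Y_{\mathcal L}$ be the compact manifold obtained by replacing each orbit by its torus of normal directions. The flow extends smoothly to $Y_{\mathcal L}$. The next lemma is the averaging argument of Schwartzman and Fried \cite{Fried}.

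\begin{lemma}\label{lem:fib}
If $\mathcal L\supset\mathcal L_0$, there is a closed one-form $\beta$ on $Y_{\mathcal L}$ with group of periods $\Z$ and $\beta(V)>0$. If a smooth involution $\iota$ of $Y$ preserves $\mathcal L$ and $\iota_*V=-V$, we can also arrange that $\iota^*\beta=-\beta$.
\end{lemma}

\begin{proof}
Let $\beta_0$ be a closed form on $Y_{\mathcal L_0}$ representing intersection with $\Sigma$. The immersion of $\Sigma$ lifts to $Y_{\mathcal L_0}$, and $\beta_0$ pulls back to an exact form on the compact surface $\Sigma$. So the integral of $\beta_0$ along an interior orbit segment differs from its number of intersections with $\Sigma$ by a bounded amount. For a segment of length $t$ the integral is therefore at least $t/t_0-O(1)$. By continuity this also holds on the boundary.

Hence the average of $\beta_0$ under the flow over a long time interval is positive on $V$. Pull it back to a form $\beta$ on $Y_{\mathcal L}$. If $\iota$ is given, replace $\beta$ by $\beta-\iota^*\beta$. Finally, rescale.
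\end{proof}

The form $\beta$ defines a fibration of $Y_{\mathcal L}$ over the circle, with compact connected fibers transverse to the flow. Let $f$ be the return map on the interior $S$ of a fiber. It preserves the finite area $d\alpha$, so it is non-wandering, and $M_f=Y\setminus\mathcal L$. An orbit of prime-period $n$ gives a simple closed Reeb orbit of period $O(n)$.

\begin{proof}[Proof of Theorem \ref{thm:reeb}]
Part i) is Theorem \ref{thm:classes} for $f$ and the homomorphism induced by $M_f\subset Y$.

For ii), let $o_1,\dots,o_k$ be the simple orbits that generate $H_1(Y;\Z)$, and assume $k\ge1$. If the flow has finitely many simple orbits, then $k=2$ by Theorem \ref{thm:two}. So assume that it has infinitely many. Let $\mathcal L$ contain $\mathcal L_0$, all the $o_i$, and at least three other orbits. Then $\chi(S)<0$, and we take the marking $\bar S\setminus S$. Identify $Y\setminus\mathcal L$ with the mapping torus of $\Phi$, and cut it along the tori swept out by the boundaries of the annuli $A_c$.

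Let $\theta$ be the natural map onto $H_1(Y;\Z)=\Z/m$. By Lemmas \ref{lem:pA} and \ref{lem:curve}, $\theta$ sends no element of a pseudo-Anosov group $K_X$, and no primitive element of a group $H_c$, to a generator. A surjection $\Z^2\to\Z/m$ sends some primitive vector to a generator. So $\theta$ is not onto on any cutting torus. Nor is it onto on the torus around an orbit of $\mathcal L$ other than the $o_i$. It also follows that each $o_i$ is an end of the mapping torus of a periodic piece.

\emph{All the $o_i$ are ends of the same such mapping torus $W$.} Every torus separates $Y$, since $H_1(Y;\Z)$ is finite. If the assertion fails, a cutting torus separates some $o_i$ from some $o_j$. Choose a prime $\ell\mid m$ such that $\theta$ vanishes modulo $\ell$ on this torus. By the Mayer--Vietoris sequence, there is a homomorphism $H_1(Y;\Z)\to\Z/\ell$ that equals $\theta$ modulo $\ell$ on the side of $o_i$ and vanishes on the side of $o_j$. It is non-zero and kills the generator $o_j$, which is absurd.

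The manifold $W$ is Seifert fibered over an orientable base, and its regular fiber is the element $\zeta$ of Section 2.4. Either $W$ is bounded by a cutting torus, or it has an end other than the $o_i$. In both cases
\begin{equation}\label{eq:fiber}
\theta(\zeta)\text{ is not a generator of }\Z/m .
\end{equation}
Fix a prime $\ell\mid m$ with $\theta(\zeta)\equiv0\pmod\ell$. On the torus around $o_i$, write $\zeta$ as $a_i$ meridians plus $b_i$ longitudes. Then $\ell\mid b_i$, and $\ell\nmid a_i$ because $\zeta$ is primitive.

\emph{We have $k\le2$.} Suppose that $k\ge3$. Take an annulus made of regular fibers that joins the end $o_1$ to the end $o_2$. It gives a chain in $Y$ with boundary $\pm(b_1o_1-b_2o_2)$, hence a cycle modulo $\ell$. This cycle has intersection number $\pm a_1\not\equiv0$ with a longitude of $o_1$, and it misses $o_3$. This is impossible, since $o_3$ generates $H_1(Y;\Z)$.

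\emph{If $m$ is a power of $\ell$, then $k\ne1$.} Suppose that $k=1$. Modulo $\ell$, the map $\theta$ vanishes on $\zeta$, and on all boundary tori and ends of $W$ except $o_1$. Remove neighborhoods of the singular fibers and of the ends, and take a section of the remaining trivial circle bundle. Its boundary circles sum to zero in homology, and $\theta$ is non-zero modulo $\ell$ on the one near $o_1$. So $\theta$ is non-zero modulo $\ell$ on some singular fiber.

This fiber is represented by an element $\gamma\in\Gamma$ such that $\gamma_\Phi$ is a non-trivial rotation of finite order of the lifted piece. The cusps of the lifted piece are periodic points of $\gamma$ that are not fixed. Hence $\gamma$ has no fixed point on the circle at infinity. By Brouwer's theorem for the closed disk, it has one in $\D$. So $\gamma$ is a power of the class of a simple orbit outside $\mathcal L$. That orbit is non-zero modulo $\ell$, so it generates $\Z/m$. This contradicts the choice of $\mathcal L$.
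\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finsler}]
The geodesic flow is the Reeb flow of the Hilbert form on the unit tangent bundle $Y$, and periods are lengths. The group $\pi_1(Y)=\Z/4$ surjects onto $\pi_1(\RP)=\Z/2$. So a closed geodesic is non-contractible exactly when its lift generates $\Z/4$. A shortest non-contractible loop is a prime geodesic of this kind. If there are finitely many, there are exactly two by Theorem \ref{thm:reeb} ii). Otherwise Theorem \ref{thm:reeb} i) applies to one of the two generators.
\end{proof}

It remains to exclude the first alternative for reversible metrics. The idea is that the reversal symmetry forces the Seifert fiber $\zeta$ to be homologous to the lift of a projective line, which contradicts \eqref{eq:fiber}.

\begin{proof}[Proof of Theorem \ref{thm:riem}]
Suppose that there are exactly two non-contractible closed geodesics. Let $\varsigma$ be a shortest non-contractible loop. It is simple, since otherwise it would split into two shorter loops, one of them non-contractible. The involution $\iota(x,v)=(x,-v)$ of $Y$ reverses the flow. The two generating orbits are the lift $o_1$ of $\varsigma$ and $o_2=\iota(o_1)$.

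The flow has infinitely many simple closed orbits, by \cite{Bangert,Franks92,DMMS} applied to the double cover. We follow the proof of Theorem \ref{thm:reeb} ii), choosing $\mathcal L$ invariant under $\iota$ and $\beta$ with $\iota^*\beta=-\beta$. Then $o_1$ and $o_2$ are ends of one Seifert piece $W$, whose fiber $\zeta$ satisfies \eqref{eq:fiber}.

We claim that $\iota_*\zeta=-\zeta$ in $H_1(Y\setminus\mathcal L;\Z)$. The peripheral subgroup of $o_i$ in $\Gamma$ is the stabilizer of a cusp $\xi$, and is isomorphic to $\Z^2$. Translation number on the circle at infinity minus $\xi$ is a non-zero homomorphism on this subgroup. It vanishes on the primitive element $\zeta$, so its kernel is $\langle\zeta\rangle$. An element outside this kernel fixes only $\xi$ at infinity, so its centralizer in $\Gamma$ is the peripheral subgroup, which is abelian. The centralizer of $\zeta$ contains the non-abelian group $\pi_1(W)$.

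Thus $\zeta^{\pm1}$ are the only primitive elements of either peripheral subgroup with non-abelian centralizer. Since $\iota$ exchanges the two peripheral subgroups up to conjugacy, $\iota_*\zeta=\pm\zeta$. The sign is negative, because $\beta$ is positive on $\zeta$ and $\iota^*\beta=-\beta$. This proves the claim.

Now view $Y$ as the bundle of oriented tangent directions. A diffeomorphism of $\RP$ takes $\varsigma$ to a projective line, and the induced diffeomorphism of $Y$ commutes with $\iota$. So we may compute in the round model. There $Y$ is a circle bundle over the sphere of oriented projective lines, and $o_1,o_2$ are the fibers over two antipodal points. The involution $\iota$ covers the antipodal map and reverses the fibers.

Put $Y'=Y\setminus(o_1\cup o_2)$, a circle bundle over an annulus, and let $\zeta_0$ be the class of its fiber. Then $H_1(Y';\Z)\cong\Z^2$. The map $\iota_*$ acts by $-1$ on $\Z\zeta_0$. It acts trivially on the quotient by $\Z\zeta_0$, because the antipodal map preserves the orientation of the equator. By the claim, the image of $\zeta$ in $H_1(Y';\Z)$ is a multiple of $\zeta_0$. This image is primitive, since the torus around $o_1$ is a deformation retract of $Y'$. So it equals $\pm\zeta_0$.

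But $\zeta_0$ is the lift of a projective line, and hence generates $H_1(Y;\Z)$. This contradicts \eqref{eq:fiber}. The theorem now follows from Theorem \ref{thm:finsler}.
\end{proof}

\begin{remark}
The exponent two in Theorem \ref{thm:reeb} i) is optimal, as the centrally symmetric examples in \cite[Theorem E]{HLW} show on $\mathbb{R}P^3$. We do not know whether it is attained by a Riemannian metric on $\RP$.
\end{remark}

\end{document}
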